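# Mating anti-polynomials with ideal polygon groups without hyperbolicity or rigidity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lee, Lyubich, Makarov and Mukherjee showed that the Schwarz reflection of the deltoid is the conformal mating of $\bar z^2$ with the ideal triangle group. We prove that every quadratic anti-polynomial with connected Julia set can be mated with this group. In any degree, every anti-polynomial with connected and locally connected Julia set can be mated with every ideal polygon group of the matching rank. Local connectivity can be dropped if there is no irrationally neutral cycle of period two. The same method proves the Bullett–Freiberger conjecture on Hecke groups for the corresponding classes of polynomials.

## 1. Introduction

### 1.1. Matings

Let $f$ be an anti-polynomial of degree $d\ge2$ with connected filled Julia set $K$. Put $J=\partial K$ and $A=\widehat{\mathbb C}\setminus K$. Let $\phi:\mathbb D\to A$ be a Böttcher map, conjugating $\bar z^d$ to $f$.

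Let $\Pi\subset\mathbb D$ be a closed ideal $(d+1)$-gon with vertices $v_0,\dots,v_d$ in counterclockwise order. Its *Nielsen map* $\rho$ acts on the half-plane cut off by each side as the reflection in that side. There is an orientation-preserving circle homeomorphism $\mathcal E$ that conjugates $\bar z^d$ to $\rho$ and sends $e^{2\pi ij/(d+1)}$ to $v_j$.

A *Schwarz reflection* is a continuous map $\sigma:\overline\Omega\to\widehat{\mathbb C}$ that is anti-meromorphic in $\Omega$ and fixes $\partial\Omega$ pointwise. Here $\Omega$ is a finite union of disjoint domains, called quadrature domains.

We call $\sigma$ a *conformal mating* of $f$ and $\rho$ if there are an orientation-preserving homeomorphism $H$ of $\widehat{\mathbb C}$ and a conformal isomorphism $\Psi:\mathbb D\to H(A)$ such that $\Omega=\widehat{\mathbb C}\setminus\overline{\Psi(\Pi)}$ and:

- **(M1)** $\sigma\circ H=H\circ f$ on $K$, and $H$ is conformal on $\operatorname{int}K$.
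- **(M2)** $\sigma\circ\Psi=\Psi\circ\rho$ on $\mathbb D\setminus\operatorname{int}\Pi$.
- **(M3)** $\Psi^{-1}\circ H\circ\phi$ extends continuously to the circle as $\mathcal E$.

If $J$ is locally connected, then $H|_K$ and $\Psi$ glue to a conjugacy from the topological mating to $\sigma$. This is the definition in [LLMM1].

### 1.2. Previous results

The matings with $\bar z^2$ and $\bar z^2-1$ were constructed in [LLMM1]. Geometrically finite quadratic maps were treated in [LLMM2]. David surgery gives matings with hyperbolic maps of all degrees ([LMMN]; see [LLM, Theorem 3.5]).

The strongest result I know is due to Luo, Lyubich and Mukherjee [LLM, Theorem 1.4]. The mating exists, and is unique, in each of these cases:

- $f$ is geometrically finite;
- $f$ is at most finitely renormalizable and all its cycles in $\mathbb C$ are repelling.

For the other maps with only repelling cycles, they obtain a combinatorial mating.

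In the holomorphic setting, Bullett and Freiberger conjectured that every degree $d$ polynomial with connected Julia set can be mated with the Hecke group $\mathcal H_{d+1}$ (see [BLLM, §1]). Such matings are known for the same two classes [LLM]. The version for parabolic rational maps is proved in [BLLM]. For $d=2$, the work of Bullett–Lomonaco [BL] and Petersen–Roesch [PR] covers all parameters except some on the boundary of the main cardioid.

The obstacle is that $\mathcal E$ is not quasisymmetric. As noted in [LMM], the available David surgery does not apply to all connected Julia sets.

### 1.3. New results

**Theorem A.** *Let $f$ be an anti-polynomial of degree $d\ge2$ with connected Julia set. Assume at least one of the following:*

1. *$J$ is locally connected;*
2. *$f$ has no irrationally neutral cycle of period two;*
3. *$d=2$.*

*Then, for every ideal $(d+1)$-gon, there is a conformal mating of $f$ with its Nielsen map. It is the Schwarz reflection of a finite union of disjoint simply connected quadrature domains. The relation $\sigma\circ H=H\circ f$ holds on an open set containing all but at most $d+1$ points of $K$.*

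Case 1 realizes every topological mating of an anti-polynomial with an ideal polygon group. Case 3 covers the entire Tricorn. Case 2 contains both classes of [LLM]. It also allows arbitrary infinitely renormalizable dynamics, Siegel and Cremer cycles of period greater than two, and any mixture of these with attracting and parabolic cycles.

**Theorem B.** *Let $f$ be a polynomial of degree $d\ge 2$ with connected Julia set. Assume that $J$ is locally connected, or that $f$ has no irrationally neutral fixed point, or that $d=2$. Then there are a degree $d$ rational map $R$ and a homeomorphism $H$ of $\widehat{\mathbb C}$ such that:*

- *$R\circ H=H\circ f$ on $K$, and $H$ is conformal on $\operatorname{int}K$;*
- *$H(A)$ is a completely invariant immediate basin of a parabolic fixed point of multiplier $1$.*

*Consequently, $f$ is mated with $\mathcal H_{d+1}$ by a $d:d$ algebraic correspondence.*

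These are existence theorems, and I do not prove uniqueness in the new cases. Existence is left open here only when three conditions hold together: $d\ge3$, $J$ is not locally connected, and there is an irrationally neutral 2-cycle (for Theorem B, fixed point).

### 1.4. Method

As in [Ha, LMMN], we replace the dynamics on $A$ and must integrate a Beltrami coefficient of unbounded dilatation. We cover the set of large dilatation by bounded degree pullbacks of disks of just two radii. This bounds the extremal widths of annuli at these two scales by a constant plus half of their maximum. The widths are therefore bounded, and the truncated solutions converge along a subsequence to a homeomorphism.

The proof borrows nice sets (see [PRL]), the use of annuli to control pinching limits [HT], and the idea of transboundary extremal length [Sch].

## 2. The integrability theorem

In §§2–4, $f$ is a polynomial or an anti-polynomial of degree $d\ge2$ with connected Julia set. We use $K,J,A,\phi$ in both cases.

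For a polynomial put $F=f$ and $q=1$. For an anti-polynomial put $F=f\circ f$ and $q=d+1$. Our standing hypothesis is:

> **(H)** $J$ is locally connected, or $F$ has no irrationally neutral fixed point, or $d=2$.

Write points of $\mathbb D$ as $e^{2\pi i\zeta/q}$, where $\zeta=x+iy$, $x\in\mathbb R/q\mathbb Z$ and $0<y\le\infty$. In this coordinate, $m=\phi^{-1}f\phi$ is $d\zeta$ or $-d\bar\zeta$. For $j\in\mathbb Z/q\mathbb Z$, put
$$S_j=\{|x-j|\le y\le 1/4\}\subset\mathbb D .$$

The external ray $x=j$ is fixed. It lands at a fixed point $\beta_j$, which for $F$ is repelling or has multiplier $1$. By Lindelöf's theorem, $\phi(\zeta)\to\beta_j$ as $y\to0$ in $S_j$. Set
$$\mathcal B=\{\beta_j\},\qquad \Sigma=\mathcal B\cup\bigcup_j\phi(S_j).$$
The set $\Sigma$ is compact.

Let $\mu$ be a measurable Beltrami coefficient with dilatation $Q=(1+|\mu|)/(1-|\mu|)$. We ignore null sets in statements about $\mu$ and $Q$. Call $\mu$ *admissible* if:

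- $\mu=0$ on $K$, and $Q$ is locally bounded on $A$;
- $Q(\phi(\zeta))\le C\log(1/y)$ on each $S_j$;
- for some $y_0\in(0,1/4]$, the ellipse field of $\mu$ equals its $f$-pullback on the open set
$$O=\widehat{\mathbb C}\setminus\big(\Sigma\cup\phi(\{y\ge y_0\})\big)\supset K\setminus\mathcal B .$$

**Theorem C.** *Assume (H), and let $\mu$ be admissible. There is an orientation-preserving homeomorphism $H$ of $\widehat{\mathbb C}$ that is conformal on $\operatorname{int}K$ and locally quasiconformal on $A$ with coefficient $\mu$. The map $HfH^{-1}$ is (anti)holomorphic on $H(O)$.*

### Results used

Besides standard facts from [Mi] and quasiconformal theory, we use the following.

**(T1)** [BFMOT, Theorem 7.5.2]. Let $X\subset K$ be a non-degenerate full continuum with $F(X)\subset X$. Then $X$ contains one of the following: an invariant parabolic domain; an attracting, Siegel or Cremer fixed point; or a repelling or parabolic fixed point at which no fixed ray lands.

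**(T2)** [RY]. Bounded attracting and parabolic Fatou components of polynomials are Jordan domains.

**(T3)** [DL, Theorem 1.2 and §1.2, item (VI)]. Let a quadratic polynomial have an irrationally neutral fixed point $z_0$. Its critical orbit lies in a compact union of arcs from $z_0$. These arcs are disjoint except at $z_0$ and are permuted according to an irrational rotation. In particular, the closure of the critical orbit contains no periodic point other than possibly $z_0$.

We need (T3) only when $d=2$ and neither of the other alternatives in (H) holds.

We also recall the local dynamics at $\beta\in\mathcal B$. If $\beta$ is repelling, put $h=\log|z-\beta|$. If $F(z)=z+a(z-\beta)^{p+1}+\cdots$ with $a\neq0$, put
$$\omega=-\frac1{pa(z-\beta)^p},\qquad h=\operatorname{Re}\omega,$$
so that $\omega\circ F=\omega+1+o(1)$. In both cases $F$ increases $h$ by a definite amount near $\beta$. These formulas and Fatou coordinates give the following standard facts.

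- **(L1)** If $U$ is a sufficiently small neighborhood of $\beta$, the points whose $f$-orbit first leaves $U$ at time $n$ tend uniformly to $\beta$ as $n\to\infty$.
- **(L2)** If $\beta$ is parabolic, the points whose orbit leaves a given neighborhood of $\beta$ have Lebesgue density zero at $\beta$.
- **(L3)** Let $\beta$ be parabolic and let $g$ be the local inverse of $F$. On a compact set of points other than $\beta$ that are attracted to $\beta$ by $g$, we have $|g^n-\beta|\asymp n^{-1/p}$ and $|(g^n)'|\asymp n^{-1-1/p}$.

## 3. Pullbacks of bounded degree

Let $Y=f^{-1}(\mathcal B)\setminus\mathcal B$. This is a finite subset of $J$ with no periodic points. Put $B(r)=\bigcup_{\beta\in\mathcal B}D(\beta,r)$. For small $r$, let $Y(r)$ be the union of the components of $f^{-1}(B(r))$ that meet $Y$, and put
$$\Lambda(r)=\bigcup_{k\ge0}f^{-k}(Y(r)).$$

The complement of $O$ is closed, forward invariant and disjoint from $Y$. Hence, for small $r$,
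$$\Lambda(r)\subset O. \tag{1}$$
In particular, $\Lambda(r)$ is a bounded open set that misses $\mathcal B$.

### 3.1. Small neighborhoods with good boundaries

**Lemma 1.** *Suppose that $J$ is locally connected or that $F$ has no irrationally neutral fixed point. Then there is $r_1>0$ such that $\mathcal B$ has arbitrarily small open neighborhoods $U$ with $\partial U\cap\Lambda(r_1)=\emptyset$.*

*Proof.* It suffices to treat each $\beta\in\mathcal B$ separately. Let $U_r$ be the component of $B(r)\cup\Lambda(r)$ containing $\beta$, and let $X=\bigcap_r\overline{U_r}$. This is a continuum. Since $f(U_r)\subset U_{Lr}$ for a constant $L$, we have $f(X)\subset X$. We first show that $X=\{\beta\}$.

Call a closed set $\Gamma\subset\mathbb C$ a *barrier* if it misses $\mathcal B$ and the closure of $\bigcup_{k\ge0}f^k(\Gamma)$ misses $Y$. A barrier misses $U_r$ for small $r$. So $X$ lies in the closure of a single component of $\mathbb C\setminus\Gamma$.

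By the classification of Fatou components, the orbit of a closed disk in the Fatou set accumulates on $J$ only at periodic points. Such disks are therefore barriers, and $X\subset J$. It follows that the bounded components of $\mathbb C\setminus X$ are Fatou components with boundary in $X$. Adding them to $X$ gives a full continuum that $F$ maps into itself.

Suppose $X\ne\{\beta\}$. Then (T1) leaves three cases.

*Case 1: $X$ contains a repelling or parabolic fixed point $w$ of $F$ at which no fixed ray lands.* Then $w\notin\mathcal B$. The point $w$ and the finitely many periodic rays landing there form a barrier. Hence $X\setminus\{w\}$ lies in one sector between these rays, and it accumulates at $w$. Near $w$, the map $F$ sends this sector to a different one. This contradicts $F(X)\subset X$.

*Case 2: $\partial\Theta\subset X$ for a bounded $F$-invariant attracting or parabolic component $\Theta$.* By (T2), $F|_{\overline\Theta}$ is conjugate to a Blaschke product of degree at least two on $\overline{\mathbb D}$. This product has infinitely many repelling cycles on the circle, and $F$ has only finitely many non-repelling cycles. So we can choose two periodic points of $\partial\Theta\setminus\mathcal B$ that are repelling for both maps.

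Let $\Gamma$ consist of these two points, the hyperbolic geodesic of $\Theta$ joining them, and a periodic external ray landing at each. In the Blaschke model, a point near an end of the geodesic follows the repelling cycle inside Stolz angles until it enters a fixed compact subset of $\mathbb D$. Thus the closure of the orbit of $\Gamma$ meets $J$ only in periodic points, and $\Gamma$ is a barrier. But $\partial\Theta$ meets both components of $\mathbb C\setminus\Gamma$, a contradiction.

*Case 3: $X$ contains a Cremer fixed point of $F$ or the boundary of an $F$-invariant Siegel disk $\Theta$.* By hypothesis, $J$ is then locally connected. So there are no Cremer points [Mi, §18], $\Theta$ is a Jordan domain, and $F|_{\overline\Theta}$ is conjugate to an irrational rotation.

Take the union of $\overline\Theta\cup f(\overline\Theta)$ with all external rays landing on it. This set is forward invariant, and it is closed in $\mathbb C$ by Carathéodory's theorem. Its points in $J$ have infinite orbits, so it misses $\mathcal B\cup Y$. A crosscut of $\Theta$ with distinct endpoints, together with a ray at each end, is therefore a barrier. We get the same contradiction as in Case 2.

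So $X=\{\beta\}$. Choose $r_1$ such that $U_{r_1}$ misses $Y(r_1)$ and is small enough for (L1).

Let $r<r_1$, and let $Z$ be a component of $\Lambda(r_1)$ that meets $D(\beta,r)$. Then $Z\subset U_{r_1}$. If $f^k(Z)\subset U_{r_1}\cap\Lambda(r_1)$, then $f^{k+1}(Z)$ is a connected subset of $\Lambda(r_1)$, so it lies in $U_{r_1}$ or misses it. Hence all points of $Z$ first leave $U_{r_1}$ at the same finite time. This time tends to infinity as $r\to0$.

By (L1), the union of $D(\beta,r)$ with all such components $Z$ shrinks to $\beta$ as $r\to0$. Every component of $\Lambda(r_1)$ lies in this open set or misses it. So its boundary misses $\Lambda(r_1)$. ∎

**Lemma 2.** *If $d=2$ and $F$ has an irrationally neutral fixed point, then the closure of the critical orbit of $f$ misses $\mathcal B$.*

*Proof.* For polynomials this is (T3). So let $f=\bar z^2+c$.

At a fixed point of $f$ we have $F'\ge0$. The neutral point therefore belongs to a 2-cycle of $f$. Since $F$ has at most four fixed points, two of the three fixed rays land at a common point $\alpha$.

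The point $\alpha$ is repelling. Otherwise it would attract the critical orbit, whereas that orbit must accumulate at every Cremer point and on every Siegel boundary.

The two rays at $\alpha$ and their negatives at $-\alpha$ cut the plane into a sector $G_1$ at $\alpha$, the sector $G_2=-G_1$, and a central part $G_0\ni0$. The action $t\mapsto-2t$ on angles shows that:

- $f$ maps each of $G_1,G_2$ bijectively onto $\mathbb C\setminus\overline{G_1}$;
- $f$ maps $G_0$ onto $G_1$ with degree two.

By the Schwarz lemma, the neutral cycle is not contained in $G_2$. It therefore has a point in $G_0$.

Truncate the degree two map $F:G_0\to\mathbb C\setminus\overline{G_1}$ by equipotentials and thicken it at $\pm\alpha$. This standard construction [Mi2] applies because $\alpha$ is repelling. It gives a quadratic-like restriction of $F$ with critical point $0$ and an irrationally neutral fixed point.

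By straightening [DH] and (T3), the closure $P$ of the $F$-orbit of $0$ misses $\mathcal B$. So does $f(P)$, because $\beta\in f(P)$ would imply $\beta=f(\beta)\in P$. ∎

### 3.2. Charts

Given a bound $N$, a *chart of radius $s$* at $z$ consists of $t\ge1$ and $\beta\in\mathcal B$ such that:

- $f^{t-1}(z)\in Y(s)$ and $f^t(z)\in D(\beta,s/2)$;
- $f^t$ has degree at most $N$ on the component $W^+$ of $f^{-t}(D(\beta,s))$ containing $z$.

All pullbacks of disks are simply connected, by the maximum principle.

**Lemma 3.** *Assume (H). For every sufficiently small $r_0$ there is $N$ with the following properties.*

*(a) For every sufficiently small $r'<r_0$ there is $r\in(0,r')$ such that every $z\in\Lambda(r/2)$ has a chart of radius $r$ or $r_0$ with $W^+\subset\Lambda(r')$.*

*(b) If the $\omega$-limit set of $z$ meets $Y$, then $z$ has charts of radius $r_0$ with arbitrarily large $t$.*

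It is essential that $N$ does not depend on $r'$.

*Proof.* In the situation of Lemma 2, all pullbacks of small disks around $\mathcal B$ are univalent. Both claims then hold with $N=1$.

Otherwise Lemma 1 applies. Take $r_0\le r_1$ so small that every critical orbit meeting $Y(r_0)$ meets $Y(r)$ for all $r>0$.

If $U\subset B(r_0/2)$ is a neighborhood from Lemma 1, call $V=Y(r_0)\cap f^{-1}(U)$ *nice*. Then $V\subset Y(r_0/2)$ and $f(\partial V)\subset\partial U$. Therefore:

> $(*)$ A connected set $Z$ with $f(Z)\subset\Lambda(r_0)$ lies in $V$ or misses $V$.

Fix a nice set $V_*$. Let $\tau\ge0$ bound the first entry times into $V_*$ of the critical orbits that meet $Y(r_0)$. Given $r'$ with $Y(r')\subset V_*$, choose a nice set $V\subset Y(r')$. Then choose $r<r'$ with $Y(r)\subset V$.

Let $z\in\Lambda(r/2)$ and $z_i=f^i(z)$. Let $k\ge0$ be the first time with $z_k\in V$.

- If the orbit visits $V_*$ after time $k$, let $l>k$ be the first such time, and put $s=r_0$.
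- Otherwise, its visit to $Y(r/2)$ must occur at time $k$. Put $l=k$ and $s=r$.

With $t=l+1$ we have $z_t\in D(\beta,s/2)$ for some $\beta$. Let $W^+$ be the corresponding pullback of $D(\beta,s)$, and put $W_i^+=f^i(W^+)$.

The set $W_l^+$ is a component of $Y(s)$. So $(*)$ applies to $W_i^+$ for $i<l$, for both $V$ and $V_*$. We obtain
$$W_i^+\cap V=\emptyset\ \ (i<k),\qquad W_k^+\subset V,\qquad W_i^+\cap V_*=\emptyset\ \ (k<i<l).$$
In particular, $W^+\subset\Lambda(r')$.

Suppose that $W_i^+$ contains a critical point $c$.

- If $i\le k$, then $k-i$ is the first entry time of $c$ into $V$. So each of the at most $d-1$ critical points accounts for at most one such $i$.
- If $k<i<l$, the orbit of $c$ meets $Y(r_0)$ but avoids $V_*$ before time $l-i$. So $l-i\le\tau$.

Counting also $i=l$, at most $d+\tau$ steps are branched. This proves (a) with $N=d^{d+\tau}$.

In (b), the orbit of $z$ never lands on $Y$ and visits every neighborhood of $Y$ infinitely often. So the construction always gives $s=r_0$, and $k\to\infty$ as $r'\to0$. ∎

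For a chart at $z$, put
$$\delta=\operatorname{dist}(z,\partial W^+),\qquad \Delta=\overline{D(z,\delta/12)}.$$
Let $W$ be the component of $f^{-t}(D(\beta,3s/4))$ containing $z$. The Schwarz lemma on $D(z,\delta)$ gives $f^t(\Delta)\subset D(\beta,2s/3)$.

In Riemann coordinates, $f^t:W^+\to D(\beta,s)$ is a Blaschke product of degree at most $N$, or the complex conjugate of one. Every point where its modulus is less than $3/4$ lies within pseudohyperbolic distance $(3/4)^{1/N}$ of a zero. Since $W$ is connected, its hyperbolic diameter in $W^+$ is bounded in terms of $N$. Koebe's theorem gives $C_0=C_0(N)>1$ such that
$$\Delta\subset W\subset D(z,C_0\delta),\qquad |w-\xi|\le C_0|w'-\xi|\quad(w,w'\in W,\ \xi\in\mathbb C\setminus W^+). \tag{2}$$

In Lemma 3(b) we have $z\in J$, so every neighborhood of $z$ contains escaping points. Hence $\delta\to0$ as $t\to\infty$.

**Lemma 4.** *As $r\to0$,*
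$$\varepsilon(r):=\sup_{s>0}\ s^{-2}\operatorname{area}\big(\Lambda(r)\cap B(s)\big)\longrightarrow0 .$$

*Proof.* We first show that $\operatorname{area}\Lambda(r)\to0$, by the usual argument for radial points. Apart from the countably many iterated preimages of $Y$, every $z\in\bigcap_r\Lambda(r)$ satisfies Lemma 3(b).

For each $\beta$, fix a disk compactly contained in $A\cap D(\beta,r_0/2)$. In a chart at $z$, the center of this disk has a preimage in $W$. By the Schwarz–Pick lemma and Koebe's theorem, $A\cap D(z,C\delta)$ contains a disk of radius $\delta/C$, with $C$ independent of the chart. Thus $z$ is not a density point of $J$. So $\bigcap_r\Lambda(r)$ has area zero, and $\operatorname{area}\Lambda(r)\to0$.

This handles scales $s$ bounded below. Small scales at a parabolic $\beta$ are handled by (L2), uniformly in $r$.

Near a repelling $\beta$, we have $z\in\Lambda(r)$ if and only if $F(z)\in\Lambda(r)$. In a linearizing coordinate, $\Lambda(r)$ therefore has the same relative area in all successive fundamental annuli. This relative area tends to zero with $r$. ∎

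## 4. Proof of Theorem C

Put $R(\beta,s)=\{2s/3\le|z-\beta|\le3s/4\}$.

**Lemma 5.** *For each small $r$, the dilatation $Q$ is bounded outside $\Lambda(r)\cup\Sigma$. For small $s$,*
$$\int_{R(\beta,s)\cap\Sigma}Q\le Cs^2\log(1/s).$$

*Proof.* Choose $y_1\le y_0$ so that $\phi(S_j\cap\{y<y_1\})\subset D(\beta_j,r)$ for all $j$. Let $z\in A\setminus\Sigma$, and let $k$ be the first time with $z_k=f^k(z)\notin O$. Then $Q(z)=Q(z_k)$.

If $z_k$ lies in the compact set $\phi(\{y\ge y_1\})$, this value is bounded. Otherwise $k\ge1$ and $z_k\in\phi(S_j\cap\{y<y_1\})$ for some $j$. One preimage of $z_k$ lies in $\Sigma$, and all the others lie in $Y(r)$. Since $z_{k-1}\in O$, we get $z\in\Lambda(r)$. This proves the first claim.

For the second, cut a small tip of $S_j$ into successive horizontal bands on which $y$ varies by the factor $\deg F$. The $\phi$-image of the $n$-th band is the image of the initial one under $g^n$, where $g$ is the local inverse of $F$. On it, $Q\le C(n+1)$.

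If $\beta$ is repelling, this image meets $R(\beta,s)$ only when $n\le C\log(1/s)$, which gives the estimate. If $\beta$ is parabolic, (L3) bounds the integral by
$$C\sum_{n\ge s^{-p}/C}n\cdot n^{-2-2/p}\le C's^2 .\qquad∎$$

### 4.1. A length–area inequality

Let $\mu_n=\mu\,\mathbf 1_{\{Q\le n\}}$, and let $Q_n$ be its dilatation. The coefficient $\mu_n$ is still invariant on $O$. Let $H_n$ be its quasiconformal solution fixing three chosen points of $A$.

For a closed round annulus $R$, let $M_n(R)$ be the extremal width (modulus) of the family of curves in $H_n(R)$ joining its two boundary components. This is the reciprocal of the conformal modulus of that annulus. Put
$$c_n(s)=\max_{\beta\in\mathcal B}M_n(R(\beta,s))<\infty .$$

Consider a chart of radius $s$. By (1), $H_nf^tH_n^{-1}$ is (anti)holomorphic of degree at most $N$ on $H_n(W^+)$. Pulling back the extremal metric of $H_n(R(\beta,s))$ gives:

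> **(3)** There is a metric on $H_n(W)$ of area at most $Nc_n(s)$ in which every curve from $H_n(\Delta)$ to $H_n(\partial W)$ has length at least $1$.

Fix $r_0,r',r$ as in Lemma 3(a). For each $z\in\Lambda(r/2)$ choose a chart given by that lemma, with data $\delta_z,\Delta_z,W_z$. Put
$$c_n^*=\max\{c_n(r),c_n(r_0)\}.$$

**Lemma 6.** *Let $R=\{a\le|w-\xi|\le b\}$. Suppose that none of the sets $W_z$, for $z\in R\cap\Lambda(r/2)$, meets both circles $|w-\xi|=a$ and $|w-\xi|=(a+b)/2$. Let $\mathcal W$ be their union. Then*
$$M_n(R)\le\frac4{(b-a)^2}\left(\int_{R\setminus\Lambda(r/2)}Q+C_1\,c_n^*\operatorname{area}\mathcal W\right),$$
*where $C_1$ depends only on $N$.*

*Proof.* Apply the $5r$-covering lemma to the disks $D(z,\delta_z/60)$. It gives countably many points $z_i\in R\cap\Lambda(r/2)$ such that their disks are disjoint and the sets $\Delta_i=\Delta_{z_i}$ cover $R\cap\Lambda(r/2)$. Write $W_i=W_{z_i}$. By (2),
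$$N\sum_i(\operatorname{diam}W_i)^2\le C_1\operatorname{area}\mathcal W .$$

Fix $k$ and put $R_k=R\setminus\bigcup_{i\le k}\Delta_i$. Let $\lambda_i$ be the metric (3) for $W_i$, extended by zero. Define
$$\lambda=\max\Big\{\|DH_n^{-1}\|\,\mathbf 1_{H_n(R_k)},\ \max_{i\le k}\,(\operatorname{diam}W_i)\lambda_i\Big\}.$$
Its area is at most $\int_{R_k}Q_n+C_1c_n^*\operatorname{area}\mathcal W$.

Let $\gamma$ cross $R$ from the outer circle to the inner one. By Fuglede's theorem, after discarding a family of modulus zero we may assume that $H_n^{-1}$ is absolutely continuous along $H_n\gamma$, with speed bounded by $\|DH_n^{-1}\|$.

Split $\gamma$ into pieces as follows. Follow it until it meets some $\Delta_i$ with $i\le k$. Continue until it first meets $\partial W_i$. Then repeat. There are finitely many pieces, since the finitely many distances $\operatorname{dist}(\Delta_i,\partial W_i)$ are positive.

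The image of a piece of the first kind has $\lambda$-length at least the Euclidean length of the piece. The image of a completed piece of the second kind has $\lambda$-length at least $\operatorname{diam}W_i$. In both cases, the $\lambda$-length is at least the distance between the endpoints of the piece.

Only the last piece can be an incomplete piece of the second kind. In that case $W_i$ meets the inner circle, so the piece starts inside the middle circle. Hence $H_n\gamma$ always has $\lambda$-length at least $(b-a)/2$.

Finally let $k\to\infty$, using that $Q_n$ is bounded and $Q_n\le Q$. ∎

### 4.2. The uniform bound

**Proposition 7.** *There is $C$ such that $c_n(s)\le C\log(1/s)$ for all $n$ and all $0<s\le r_0$.*

*Proof.* Fix $r_0$, and with it $N$, $C_0$ and $C_1$. We will choose $r'$.

Let $z\in R(\beta,s)\cap\Lambda(r/2)$. The disk $D(z,\delta_z)$ lies in $\Lambda(r')$, which misses $\beta$. So $\delta_z\le s$, and the disk lies in $B(2s)$. It follows that
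$$\pi\delta_z^2\le4\varepsilon(r')s^2 .$$

By Lemma 4 and (2), if $r'$ is small then $\operatorname{diam}W_z<s/24$ for all such $z$ and $s$. Lemma 6 then applies to $R(\beta,s)$, for which $b-a=s/12$. Also $\mathcal W\subset\Lambda(r')\cap B(s)$. Together with Lemma 5, this gives
$$c_n(s)\le C(r)\log(1/s)+576\,C_1\varepsilon(r')\,c_n^* .$$

Choose $r'$ so small that also $576\,C_1\varepsilon(r')\le\frac12$, and fix the corresponding $r$. Taking $s=r$ and $s=r_0$ gives
$$c_n^*\le C(r)\log(1/r)+\tfrac12c_n^* .$$
Since $c_n^*$ is finite, it is bounded independently of $n$. Substituting this bound in the previous inequality proves the claim. ∎

**Proposition 8.** *For every $\xi\in\mathbb C$ and $b>0$,*
$$\sup_nM_n(\{a\le|w-\xi|\le b\})\longrightarrow0\qquad(a\to0).$$
*The same holds at $\infty$ in the coordinate $1/w$.*

*Proof.* By the Grötzsch inequality, it suffices to find disjoint annuli $R_k$, centered at $\xi$ and shrinking to it, with
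$$\sum_k\frac1{\sup_nM_n(R_k)}=\infty .$$
There are four cases.

*Case 1: $\xi\in A$.* The claim holds because $Q$ is bounded near $\xi$.

*Case 2: the orbit of $\xi$ lands on $\mathcal B$.* For $\xi\in\mathcal B$, use $R_k=R(\xi,2^{-k})$. Proposition 7 gives $M_n(R_k)\le Ck$.

If $\xi$ first lands on $\mathcal B$ at time $t\ge1$, then near $\xi$ the map $f^t$ is a finite branched cover preserving every $\mu_n$. Pulling back metrics transfers the conclusion from $f^t(\xi)$ to $\xi$.

*Case 3: the $\omega$-limit set of $\xi$ meets $Y$.* Lemma 3(b) gives charts of radius $r_0$ with $\delta\to0$. By (2) and (3),
$$M_n(\{\delta/12\le|w-\xi|\le C_0\delta\})\le Nc_n(r_0).$$
This is uniformly bounded by Proposition 7.

*Case 4: all remaining points.* Here $\xi\in K\setminus\Sigma$, and $\xi\notin\Lambda(r_0)$ for a sufficiently small $r_0$. Use Lemma 3(a) with this $r_0$. None of the resulting sets $W^+$ contains $\xi$.

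By (2), Lemma 6 applies to $R=\{a\le|w-\xi|\le2C_0a\}$, and $\mathcal W\subset \overline{D(\xi,2C_0^2a)}$. For small $a$, the annulus $R$ misses $\Sigma$. Lemmas 5 and 6 and Proposition 7 then bound $M_n(R)$ independently of $n$ and $a$. ∎

### 4.3. Passing to the limit

By Proposition 8 and the normalization, the maps $H_n$ are equicontinuous on the sphere. Pass to a subsequence converging uniformly to a map $H$.

On each relatively compact subdomain of $A$ containing the three normalizing points, $\mu_n=\mu$ for large $n$. Hence $H|_A$ is a locally quasiconformal embedding with coefficient $\mu$. On $\operatorname{int}K$, the map $H$ is holomorphic.

We show that $H$ is injective. Suppose first that $H$ is nonconstant on every neighborhood of $\xi$, and let $\xi'\ne\xi$. By Proposition 8 there is an annulus $R$ with $\sup_nM_n(R)<\infty$ that separates $\xi$ from $\xi'$ and from two of the normalizing points.

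The annuli $H_n(R)$ have conformal moduli bounded below. Both of their complementary components have spherical diameters bounded below. By Teichmüller's modulus estimate, the distance between these components is bounded below. Hence $H(\xi)\ne H(\xi')$.

This applies to every $\xi\in\overline A$. If $H$ were constant on a disk in a bounded Fatou component, it would be constant on the closure of that component. That is impossible, because the boundary of the component lies in $\overline A$. So the argument applies to every $\xi$.

Thus $H$ is an orientation-preserving homeomorphism, and $H_n^{-1}\to H^{-1}$ uniformly. On $H(O)$, the map $HfH^{-1}$ is a locally uniform limit of the (anti)holomorphic maps $H_nfH_n^{-1}$. This proves Theorem C. ∎

## 5. Proof of Theorem A

Now $f$ is an anti-polynomial and $q=d+1$. We regard $\mathcal E$ as defined on $\mathbb R/q\mathbb Z$.

We use the following consequence of the Lipschitz Schoenflies theorem [Tu]. If two Jordan regions are bounded by bi-Lipschitz images of a circle, then every bi-Lipschitz homeomorphism between their boundaries extends to one between the regions.

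**Lemma 9.** *The map $\mathcal E$ extends to a homeomorphism $\psi$ of $\overline{\mathbb D}$, locally quasiconformal in $\mathbb D$, such that:*

*(a) $\psi\circ m=\rho\circ\psi$ on $\{y<1/(4d)\}\setminus\bigcup_jS_j$;*

*(b) $\psi(S_j)$ is a horodisk at $v_j$ meeting only the two adjacent sides of $\Pi$, and the dilatation of $\psi$ on $S_j$ is at most $C\log(1/y)$;*

*(c) $\psi^{-1}(\Pi)\subset\{y\ge1/4\}\cup\bigcup_jS_j$.*

*Proof.* We match two locally finite tilings of $\mathbb D$.

*Source tiling.* Put $Z_k=d^{-k}\mathbb Z/q\mathbb Z$ for $k\ge0$, and $Z_{-1}=\emptyset$. To $a\in Z_k\setminus Z_{k-1}$ attach the triangle of level $k$,
$$S_a=\{|x-a|\le y\le d^{-k}/4\}.$$
For $k\ge1$, to each interval $I$ between consecutive points of $Z_{k-1}$ attach the trapezoid of rank $k$,
$$T_I=\{x\in I,\ \operatorname{dist}(x,\partial I)\ge y,\ d^{-k}/4\le y\le d^{1-k}/4\}.$$
These cells and $T_*=\{y\ge1/4\}$ tile $\mathbb D$.

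*Target tiling.* The reflection group tessellates $\mathbb D$ by $\Pi_*=\Pi$ and the ideal polygons $\Pi_I$ with vertices $\mathcal E(I\cap Z_k)$. Choose a group-invariant family of disjoint closed horodisks $S'_a$ at the points $\mathcal E(a)$. Take them so small that each meets only the sides ending at its base point. Remove their interiors from the polygons to get compact cells $T'_I$ and $T'_*$.

In both tilings, the cell indexed by $I$ has $2(d+1)$ edges. Every second edge is shared with a cell indexed by a point of $I\cap Z_k$. The remaining edges are shared with the cells of the $d$ subintervals of $I$ and of its parent, where the parent in rank one is $*$. The cyclic orders agree, and they also agree around the central cells. So the tilings are combinatorially isomorphic.

*Edges and first cells.* Map each edge to its partner at constant speed, using Euclidean length in $\zeta$ and hyperbolic length in the target. Extend this map to bi-Lipschitz maps on $T_*$ and on the rank one trapezoids.

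*Triangles of level zero.* Choose a Möbius coordinate $w$ in which $v_j=\infty$, $S'_j=\{\operatorname{Im}w\ge0\}$, and the edge shared with $T'_*$ is $[-\frac12,\frac12]$. By reflection, the other edges of $S'_j$ are the integer translates of this one.

The prescribed values on the slanted sides of $S_j$ are then $\psi(j\pm y+iy)=\mp u(y)$. Here $u(d^{-k}/4)=k+\frac12$, and $u$ is affine between these heights. For $y\le1/(4d)$, set
$$\psi(j+x+iy)=u(y)\exp\Big(\frac{\pi i}2\Big(1+\frac xy\Big)\Big).$$

The coordinates $(x/y,\log y)$ are uniformly quasiconformal on the triangle. In them, the two partial derivatives of $\psi$ are orthogonal and have lengths $\pi u/2$ and $y|u'|\asymp1$. So the dilatation is $O(u)=O(\log(1/y))$.

Map the remaining top part of $S_j$ onto the half-disk of radius $3/2$ by a bi-Lipschitz extension of its boundary values.

*Remaining cells.* The map $m$ sends each remaining source cell, by a similarity, onto a cell of rank or level one less. On the partner cell, $\rho$ is a single reflection and maps onto the partner of the image. Define $\psi=\rho^{-1}\psi m$ inductively, using that reflection. This agrees with the edge values, because similarities and hyperbolic isometries preserve constant speed.

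We obtain a locally quasiconformal homeomorphism of $\mathbb D$ satisfying (a)–(c).

It remains to check the boundary values. The cells $T_{I'}$ with $I'\subset I$, and the cells $S_a$ with $a\in\operatorname{int}I$, map into the hyperbolic half-plane over $\mathcal E(I)$. Its Euclidean diameter tends to zero with $|I|$. Also, $\psi(\zeta)\to\mathcal E(a)$ as $\zeta\to a$ in $S_a$. Hence $\psi$ extends continuously by $\mathcal E$. ∎

Let $\mu$ be the Beltrami coefficient of $\psi\circ\phi^{-1}$ on $A$, extended by zero on $K$. By Lemma 9, it is admissible with $y_0=1/(4d)$.

The hypotheses of Theorem A imply (H), since $F'\ge0$ at fixed points of $f$. Let $H$ be given by Theorem C. Then
$$\Psi=H\circ\phi\circ\psi^{-1}:\mathbb D\to H(A)$$
is conformal. Define
$$\sigma=\begin{cases}HfH^{-1}&\text{on }H(K),\\ \Psi\rho\Psi^{-1}&\text{on }\Psi(\mathbb D\setminus\operatorname{int}\Pi).\end{cases}$$
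Properties (M1)–(M3) hold by construction. We check that $\sigma$ is a Schwarz reflection.

By Lemma 9(b) and (c), the set $T=\overline{\Psi(\Pi)}$ equals $\Psi(\Pi)\cup H(\mathcal B)$. Its complement $\Omega$ is the union of the open sets $H(O)$ and $\Psi(\mathbb D\setminus\Pi)$.

By Lemma 9(a), $\sigma=HfH^{-1}$ on $H(O)$. So $\sigma$ is anti-meromorphic on both open sets. It is also continuous along the sides of $\Psi(\Pi)$ and fixes them pointwise.

Near $H(\beta)$, for $\beta\in\mathcal B$, the domain of $\sigma$ is covered by $H(O)$ and $H(\Sigma)$. On $H(O)$ we have $\sigma=HfH^{-1}$, which is continuous at $H(\beta)$. For $H(\Sigma)$, note that $\rho$ maps the horodisk $S'_j$ into itself where defined and fixes $v_j$, and that $\Psi(w)\to H(\beta_j)$ as $w\to v_j$ in $S'_j$. So $\sigma$ is continuous at $H(\beta)$ and fixes it.

Finally, $T$ is connected, is the closure of its interior, and has a finite graph as its boundary. Hence $\Omega$ has finitely many components. Each is simply connected and is the interior of its closure. After a Möbius change of coordinate placing $\infty$ in $\operatorname{int}T$, these are quadrature domains with Schwarz reflection $\sigma$. This proves Theorem A. ∎

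## 6. Proof of Theorem B

Now $q=1$ and $m(\zeta)=d\zeta$. Put
$$D_0=S_0\cup\{y\ge1/4\},\qquad D_1=m^{-1}(D_0)\supset D_0 .$$
The set $D_1$ consists of $\{y\ge1/(4d)\}$ and $d$ triangles. We will turn $D_0$ into an attracting petal.

**A coordinate on $D_0$.** First map $D_0$ onto the closed right half-plane. On $S_0$ use
$$x+iy\mapsto\big(1-\log_d(4y)\big)\,e^{\pi ix/(2y)} .$$
Extend this by a bi-Lipschitz map from the disk $\{y\ge1/4\}$ onto the right unit half-disk, sending the center to $1/2$.

Next keep the strip $|\operatorname{Im}w|\le1$ fixed, and double the angles of the two remaining quadrants at their vertices $\pm i$. The composition is a locally bi-Lipschitz homeomorphism
$$\chi:D_0\to\mathbb C\setminus\{\operatorname{Re}w<0,\ |\operatorname{Im}w|<1\}.$$
It satisfies $\chi(\pm y+iy)=\log_d(4y)\pm i$. As in Lemma 9, its dilatation on $S_0$ is $O(\log(1/y))$.

**The new map on $\mathbb D$.** The map $\theta=\chi^{-1}(\chi+1)$ embeds $D_0$ in itself and omits the center, which is the only critical value of $m$. It agrees with $m$ on the two slanted sides of $S_0\cap\{y\le1/(4d)\}$. These are the only points that it sends to $\partial D_0$.

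Hence $\theta$ lifts to an embedding $\kappa:D_0\to D_1$ with $m\circ\kappa=\theta$ that is the identity on those two sides. The rest of $\partial D_0$ is a crosscut of $D_1$. Its $\kappa$-image is a crosscut with the same endpoints.

Define $\kappa$ to be the identity outside $D_1$, on $\partial D_1$, and on small tips of the other $d-1$ triangles of $D_1$. Extend it over the remaining compact Jordan region by [Tu]. This gives a locally quasiconformal homeomorphism $\kappa$ of $\mathbb D$.

The map $G=m\circ\kappa$ is a locally quasiregular branched cover of degree $d$. It equals $\theta$ on $D_0$. It equals $m$ outside $D_1$, and also outside $S_0\cup\{y\ge y_0\}$ for some $y_0>0$. Since $G(D_1)=D_0$, every compact subset of $\mathbb D$ is mapped into $D_0$ by an iterate of $G$.

**Straightening.** The Beltrami coefficient of $\chi$ is $G$-invariant on $D_0$. Spread it over $\mathbb D$ by pullback under $G$, transfer it to $A$ by $\phi$, and extend it by zero. The result is admissible. Let $H$ be given by Theorem C, and define
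$$R=\begin{cases}HfH^{-1}&\text{on }H(K),\\ H\phi\,G\,\phi^{-1}H^{-1}&\text{on }H(A).\end{cases}$$

This map is holomorphic on $H(O)$, where it equals $HfH^{-1}$. It is holomorphic on $H(A)$ by invariance of the coefficient. These two sets cover the sphere except for $H(\beta_0)$. The map $R$ is continuous there too, because $\theta(\zeta)$ tends to the apex of $S_0$ when $\zeta\in S_0$ does. So $R$ is rational of degree $d$.

The domain $H(A)$ is simply connected and completely invariant, and on it $R^n\to H(\beta_0)$ locally uniformly. Its boundary $H(J)$ lies in the Julia set of $R$, because every nonempty relatively open subset of $J$ eventually covers $J$ under $f$. Thus $H(A)$ is a Fatou component whose orbits converge to a boundary fixed point. It is therefore a parabolic basin, and the fixed point has multiplier $1$.

The Main Theorem of [BLLM] states that every degree $d$ rational map with such a completely invariant, simply connected basin is mated with $\mathcal H_{d+1}$ by a $d:d$ correspondence. This correspondence is the composition of a conformal involution with the deleted covering correspondence of a polynomial of degree $d+1$. Composing their conjugacy with $H|_K$ shows that it is a mating of $f$ with $\mathcal H_{d+1}$, with conjugacy conformal on $\operatorname{int}K$. ∎

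## References

- **[BFMOT]** A. Blokh, R. Fokkink, J. Mayer, L. Oversteegen, E. Tymchatyn, *Fixed point theorems for plane continua with applications*, Mem. Amer. Math. Soc. 224 (2013); arXiv:1004.0214.
- **[BL]** S. Bullett, L. Lomonaco, *Mating quadratic maps with the modular group III: the modular Mandelbrot set*, Adv. Math. (2024).
- **[BLLM]** S. Bullett, L. Lomonaco, M. Lyubich, S. Mukherjee, *Mating parabolic rational maps with Hecke groups*, arXiv:2407.14780.
- **[DH]** A. Douady, J. Hubbard, *On the dynamics of polynomial-like mappings*, Ann. Sci. Éc. Norm. Supér. 18 (1985).
- **[DL]** D. Dudko, M. Lyubich, *Uniform a priori bounds for neutral renormalization*, arXiv:2210.09280. Item (VI) of its §1.2 rests on the authors' companion paper on sector bounds, cited there.
- **[Ha]** P. Haïssinsky, *Chirurgie parabolique*, C. R. Acad. Sci. Paris 327 (1998).
- **[HT]** P. Haïssinsky, Tan Lei, *Convergence of pinching deformations and matings of geometrically finite polynomials*, Fund. Math. 181 (2004).
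- **[LLM]** Y. Luo, M. Lyubich, S. Mukherjee, *A general dynamical theory of Schwarz reflections, B-involutions, and algebraic correspondences*, arXiv:2408.00204.
- **[LLMM1]** S.-Y. Lee, M. Lyubich, N. Makarov, S. Mukherjee, *Dynamics of Schwarz reflections: the mating phenomena*, arXiv:1811.04979.
- **[LLMM2]** S.-Y. Lee, M. Lyubich, N. Makarov, S. Mukherjee, *Schwarz reflections and the Tricorn*, arXiv:1812.01573.
- **[LMM]** Y. Luo, M. Mj, S. Mukherjee, *Mateability of Fuchsian lattices with polynomials, and failure of algebraicity*, arXiv:2611.25006.
- **[LMMN]** M. Lyubich, S. Merenkov, S. Mukherjee, D. Ntalampekos, *David extension of circle homeomorphisms, welding, mating, and removability*, arXiv:2010.11256.
- **[Mi]** J. Milnor, *Dynamics in One Complex Variable*, 3rd ed., Princeton University Press, 2006.
- **[Mi2]** J. Milnor, *Periodic orbits, external rays and the Mandelbrot set: an expository account*, Astérisque 261 (2000).
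- **[PR]** C. L. Petersen, P. Roesch, *The parabolic Mandelbrot set*, arXiv:2107.09407.
- **[PRL]** F. Przytycki, J. Rivera-Letelier, *Statistical properties of topological Collet–Eckmann maps*, Ann. Sci. Éc. Norm. Supér. 40 (2007).
- **[RY]** P. Roesch, Y. Yin, *Bounded critical Fatou components are Jordan domains for polynomials*, Sci. China Math. 65 (2022); arXiv:0909.4598.
- **[Sch]** O. Schramm, *Transboundary extremal length*, J. Anal. Math. 66 (1995).
- **[Tu]** P. Tukia, *The planar Schönflies theorem for Lipschitz maps*, Ann. Acad. Sci. Fenn. Ser. A I Math. 5 (1980).
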